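\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Algebraic uniformization by the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete noncompact K\"ahler manifold $M^n$ with positive bisectional curvature is an affine space in a canonical way. The holomorphic functions which are rational in the square integrable pluri-anticanonical sections form a polynomial ring, whose generators map $M$ biholomorphically onto $\C^n$. These coordinates have minimal growth, and in them the metric is bounded below by the Euclidean metric times a power of $1+|z|$. No volume growth condition or upper curvature bound is assumed. We also prove that the normalized volume forms of the K\"ahler-Ricci flow converge to the Euclidean one. If the volume growth is not maximal, the flow subconverges to a steady soliton on $\C^n$ after polynomial changes of coordinates of bounded degree.
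\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g_0)$ be a connected complete noncompact K\"ahler manifold, and consider the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\p g_{i\bar j}}{\p t}=-R_{i\bar j},\qquad g(0)=g_0 .
\end{equation}
Chau, Li and Tam \cite{CLT} showed that for a $U(n)$-invariant metric on $\C^n$ with nonnegative bisectional curvature, \eqref{krf} has a longtime solution which converges after rescaling to the Euclidean metric $g_e$. In their setting the coordinates are given in advance and are tied to the metric: one has $g_0\ge c(1+|z|)^{-2}g_e$. We show here that every complete metric of positive bisectional curvature has coordinates of this kind, and that the flow finds them.

Our main result is the following (the terms are explained in Definition \ref{d1}).

\begin{thm}\label{T1}
Let $(M^n,g_0)$ be a complete noncompact K\"ahler manifold with positive bisectional curvature. There is a biholomorphism $z=(z_1,\dots,z_n):M\to\C^n$ such that
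\begin{enumerate}
\item[(i)] $\cP(M)=\C[z_1,\dots,z_n]$;
\item[(ii)] for some $c,N>0$,
\begin{equation}\label{tame}
g_0\ge c\,(1+|z|)^{-N}g_e,
\end{equation}
and a biholomorphism with this property is unique up to a polynomial automorphism of $\C^n$;
\item[(iii)] the $z_i$ have minimal growth and are of exponential type.
\end{enumerate}
\end{thm}

The proof is contained in Theorem \ref{t-coord} and Propositions \ref{p-max}, \ref{p-field} and \ref{p-growth}. Fix $p\in M$. We write $r$ for the $g_0$-distance from $p$, $B(r)$ for the corresponding ball, and $\|h\|_r=\sup_{B(r)}|h|$.

\begin{defn}\label{d1}
$\bullet$ $\cK(M)$ is the field of meromorphic functions generated by the quotients $s/s'$, where $s,s'$ are holomorphic sections of the same power $K_M^{-m}$, $m\ge1$, which are square integrable with respect to $g_0$.

$\bullet$ $\cP(M)$ is the ring of holomorphic functions in $\cK(M)$.

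$\bullet$ A holomorphic function $h$ has \emph{minimal growth} if for every nonconstant holomorphic $h'$ there is $C$ with $\log\|h\|_r\le C\log\|h'\|_{Cr}$ for all large $r$. It is of \emph{exponential type} if $|h|\le Ce^{Cr}$.

$\bullet$ $g_0$ has \emph{maximal volume growth} if $\Vol B(r)\ge cr^{2n}$ for all $r$.
\end{defn}

Theorem \ref{T1} joins two conjectures of Yau. The uniformization conjecture asserts that $M$ is biholomorphic to $\C^n$. The finite generation conjecture asserts that the ring of holomorphic functions of polynomial growth is finitely generated. Under maximal volume growth, after work of Mok \cite{Mok} and Chau-Tam \cite{CT06}, Liu \cite{Liu2,Liu3} proved both and obtained coordinates of polynomial growth. In that case $\cP(M)$ is the ring of functions of polynomial growth, and Theorem \ref{T1} follows quickly from his work. In all other cases every holomorphic function of polynomial growth is constant \cite{Liu1}, so finite generation in its original form says nothing. These cases are the new content of Theorem \ref{T1}.

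Without maximal volume growth, algebraic methods were developed by Chen-Zhu \cite{CZ09} and Datar-Pingali-Seshadri \cite{DPS1,DPS2}; the latter authors uniformized surfaces of positive sectional curvature. The uniformization conjecture was recently proved in all dimensions in a preprint of OpenAI \cite{OA}. There the biholomorphism is the limit of an iteration scheme, and the theorem asserts nothing about its growth. When $n\ge2$, the group of automorphisms of $\C^n$ is so large that the existence of a biholomorphism does not relate $g_0$ to any particular coordinates. Knowing in addition that $M$ is affine algebraic would not give (i) either, since the biholomorphism need not be algebraic.

We take from \cite{OA} the existence of a longtime solution to \eqref{krf} satisfying the Harnack inequality, stated as Theorem \ref{t-flow} below. We do not use the uniformization theorem of \cite{OA} or its complex dynamics. Our second result describes this solution in the coordinates $z$.

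\begin{thm}\label{T2}
Let $g_0$ be as in Theorem \ref{T1}, let $g(t)$ be the solution in Theorem \ref{t-flow}, and identify $M$ with $\C^n$ by $z$. Then
\begin{enumerate}
\item[(i)] the volume form of $g(t)$, normalized at $p$, converges to the Euclidean volume form locally uniformly as $t\to\infty$;
\item[(ii)] if $g_0$ does not have maximal volume growth, there are $t_k\to\infty$ and polynomial automorphisms $A_k$ of bounded degree such that $R(p,t_k)\,(A_k)_*g(t_k)$ converges smoothly on compact sets to a complete steady gradient K\"ahler-Ricci soliton on $\C^n$ with nonnegative bisectional curvature and positive Ricci curvature.
\end{enumerate}
\end{thm}

Here $R$ is the scalar curvature. If we compose the $A_k$ with slowly dilating linear maps and rescale, the limit in (ii) becomes $g_e$, as in \cite{CLT}. Soliton limits of the flow in the Cheeger-Gromov sense were obtained under curvature bounds by Cao \cite{Cao97} and Chau-Tam \cite{CT11}.

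The coordinates will be generalized eigenfunctions of a contracting holomorphic vector field. This idea is due to Liu \cite{Liu3} in the case of maximal volume growth. We obtain the field differently. At suitable times the flow is close near $p$ to a steady soliton whose potential comes from a global plurisubharmonic function. The soliton field is bounded, so an arbitrarily small multiple of the potential is an adequate weight for the $L^2$ estimate. The resulting global field raises degrees by at most $\e$ and hence, by finite dimensionality, does not raise them at all.

The paper is organized as follows. In \S2 we construct a global Ricci potential, and in \S3 we find the soliton limit. The coordinates are constructed in \S4. In \S5 we finish the proof of Theorem \ref{T1}, and in \S6 we prove Theorem \ref{T2}. The other results we quote are stated in the appendix.

\section{The Ricci potential}

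From now on $g_0$ is as in Theorem \ref{T1}. We use $|v|^2=g_{i\bar j}v^i\bar v^j$, $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $R=g^{i\bar j}R_{i\bar j}$. The least eigenvalue of $\Ric$ is denoted by $\lambda$, the distance and volume form of $g(t)$ by $d_t$ and $dV_t$, and the unit ball of $\C^n$ by $\B$. The letters $c,C$ stand for positive constants which may change from line to line.

\begin{thm}[\cite{OA}]\label{t-flow}
The flow \eqref{krf} has a smooth solution on $M\times[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] Each $g(t)$ is complete and has nonnegative bisectional curvature.
\item[(ii)] For $t>0$ and every $(1,0)$ vector $V$,
\begin{equation}\label{harnack}
\p_tR_{i\bar j}+R_{i\bar k}R_{k\bar j}+\nabla_VR_{i\bar j}+\nabla_{\bar V}R_{i\bar j}+R_{i\bar jV\bar V}+\frac{R_{i\bar j}}t\ge0 .
\end{equation}
\item[(iii)] $F(x,t):=\log\big(\det g_0(x)/\det g(x,t)\big)\le C_x(1+t)$.
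\end{enumerate}
\end{thm}

The solution and (iii) are in \cite[Theorem 3.1]{OA}. Parts (i) and (ii) are the joint positivity and completeness results proved in the subsequent sections of that paper. For solutions of bounded curvature, \eqref{harnack} is Cao's inequality \cite{Cao92}. We use nothing about $g(t)$ beyond these three properties.

Note that $g(t)$ is nonincreasing and $\p_tF=R$. Put
\[
\tau(t)=F(p,t),\qquad q(t)=tR(p,t)=\frac{d\tau}{d\log t}.
\]

\begin{prop}\label{p-pot}
The limit $\psi_0=\lim_{t\to\infty}(\tau(t)-F(\cdot,t))$ exists locally uniformly. The function $\psi_t=\psi_0+F(\cdot,t)$ is smooth, and
\[
\ddb\psi_t=\Ric(g(t))>0,\qquad \p_t\psi=R=\Delta\psi,\qquad \psi_t(p)=\tau(t).
\]
As $t\to\infty$, both $g(t)$ and $\p\psi_t$ tend to zero locally uniformly. The measure $d\mu=e^{\psi_t}dV_t$ is independent of $t$ and is the limit of $e^{\tau(t)}dV_t$.
\end{prop}

The proof rests on three consequences of \eqref{harnack}.

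\begin{lem}\label{l-har}
Let $0<t<t'$.
\begin{enumerate}
\item[(a)] Let $\phi$ be $R$ or $\lambda$, and let $\gamma:[t,t']\to M$ join $x$ to $y$. Then
\[
t\phi(x,t)\le t'\phi(y,t')\exp\int_t^{t'}|\dot\gamma|^2_{g(s)}\,ds .
\]
In particular the exponent may be replaced by $d_t(x,y)^2/(t'-t)$.
\item[(b)] For a fixed covector $\xi\neq0$, $\log|\xi|^2_{g(t)}$ is convex in $\log t$.
\item[(c)] $|\p F(\cdot,t')-\p F(\cdot,t)|^2_{g(t)}\le\big(t'R(\cdot,t')-tR(\cdot,t)\big)/t$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Transport a $(1,0)$ vector along $\gamma$ by $\nabla_sv=\frac12\Ric(v)$. This preserves inner products. Since $R_{v\bar vV\bar V}\le|V|^2\Ric(v,\bar v)$, inequality \eqref{harnack} gives
\[
\frac d{ds}\big(s\Ric(v,\bar v)\big)\ge-|\dot\gamma|^2\,s\Ric(v,\bar v).
\]
Integrate. For $R$, sum over a unitary frame. For $\lambda$, let $v(t')$ be an eigenvector for the least eigenvalue.

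(b) Let $\eta=|\xi|^2_{g(t)}$ and let $v$ be the vector dual to $\xi$. Then $\eta'=\Ric(v,\bar v)$, and \eqref{harnack} with $V=0$ gives $\eta''+\eta'/t\ge|\Ric(v)|^2\ge(\eta')^2/\eta$.

(c) The trace of \eqref{harnack} gives $|v(R)|^2\le s^{-1}\p_s(sR)\Ric(v,\bar v)$ at time $s$, for any $(1,0)$ vector $v$. Integrate $v(R)$ over $[t,t']$, apply the Cauchy-Schwarz inequality, and use $\int_t^{t'}\Ric(v,\bar v)\,ds\le|v|^2_{g(t)}$.
\end{proof}

By (a), $tR$ and $t\lambda$ are nondecreasing at each point. So $\lambda>0$ everywhere, and $\tau$ increases to $\infty$. Since $q(t)\log2\le\tau(2t)$, Theorem \ref{t-flow}(iii) gives
\begin{equation}\label{Rp}
R(p,t)\le C\qquad(t\ge1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p-pot}]
On a compact set and for $t\ge1$ we have $t\lambda\ge c$, and so $g(t)\le t^{-c}g_0$. We also have $R\le C$ there, by \eqref{Rp} and Lemma \ref{l-har}(a). Lemma \ref{l-har}(c) now gives
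\[
|\p F(\cdot,t')-\p F(\cdot,t)|_{g_0}\le Ct^{-c/2}\qquad(t\le t'\le2t).
\]
Hence $\p F(\cdot,t)$ converges locally uniformly. So $\psi_0$ exists and $\p\psi_t\to0$.

Next, $\ddb F=\Ric(g(t))-\Ric(g_0)$, and $0\le\Ric(g(t))\le Cg(t)\to0$ on compact sets. Thus $\ddb\psi_0=\Ric(g_0)$ as currents, and $\psi_0$ is smooth. The remaining statements follow from the definitions.
\end{proof}

\section{Soliton limits}

In this section and the next we assume that $q(t)\to\infty$. We will see in \S5 that otherwise $g_0$ has maximal volume growth.

\begin{thm}\label{t-sol}
Suppose $q(t)\to\infty$. There are $t_k\to\infty$ such that, with
\[
R_k=R(p,t_k),\quad \tau_k=\tau(t_k),\quad g_k=R_kg(t_k),\quad f_k=\psi_{t_k}-\tau_k,
\]
the following hold.
\begin{enumerate}
\item[(i)] $(M,g_k,f_k,p)$ converges smoothly in the pointed sense to $(S,g_S,f,o)$, where $g_S$ is a complete K\"ahler metric of nonnegative bisectional curvature and
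\[
f_{i\bar j}=R_{i\bar j}>0,\qquad\nabla_i\nabla_jf=0,\qquad R+|\p f|^2=1,\qquad df(o)=0 .
\]
\item[(ii)] There are holomorphic embeddings $\Phi_k:\B\to M$, converging to a chart of $S$, with $\Phi_k(0)=p$, $C^{-1}g_e\le\Phi_k^*g_k\le Cg_e$ and $|f_k\circ\Phi_k|\le C$. Every compact set lies in $\Phi_k(\frac12\B)$ for large $k$.
\item[(iii)] $g_k\le Ce^{-c\tau_k}g_0$ at $p$.
\end{enumerate}
\end{thm}

We need two lemmas in order to choose the times. The use of $\tau$ as a clock, the comparison of contraction rates through the logarithm of a norm, and the selection of intervals with pinched Ricci curvature all appear in \cite{OA}. We prove the versions that we need.

\begin{lem}\label{l-rate}
There is $c_0>0$, depending only on $g_0$ and $p$, with the following property. Let $t\ge1$, and let $\Phi:\B\to M$ be a local biholomorphism with $\Phi(0)=p$ and $\Lambda^{-1}g_e\le R(p,t)\Phi^*g(t)\le\Lambda g_e$. Then every covector $\xi$ at $p$ with $|\xi|_{g_0}=1$ satisfies
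\[
\log|\xi|^2_{g(t)}\ge c_0\tau(t)-C(\Lambda).
\]
\end{lem}

\begin{proof}
Let $y$ be coordinates centered at $p$. Let $\chi\le0$ be supported in the coordinate ball, smooth away from $p$, and equal to $\log|y|^2$ near $p$. Let $\alpha$ be the $1$-form on $\B$ with constant coefficients which equals $\Phi^*\xi$ at $0$. The bisectional curvature of $g_0$ is nonnegative, and has a positive lower bound on the support of $\chi$. Hence
\[
w=\log|\alpha|^2_{\Phi^*g_0}+c_1\,\chi\circ\Phi
\]
is plurisubharmonic for some $c_1>0$ depending only on $g_0$ and $\chi$. As $g(t)\le g_0$, we have $w\le\log|\xi|^2_{g(t)}+C$.

By the definition of $\tau$ there is a Euclidean unit vector $e$ such that
\[
|d\Phi_0(e)|_{g_0}^2\ge e^{\tau/n}|d\Phi_0(e)|^2_{g(t)}\ge C^{-1}e^{\tau/n},
\]
where we used \eqref{Rp}. The function $w(\zeta e)-c_1\log|\zeta|^2$ is subharmonic on the unit disc, and its value at $0$ is at least $c_1\tau/n-C$. The maximum principle gives the lemma with $c_0=c_1/n$.
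\end{proof}

\begin{lem}\label{l-times}
There are $t_k\to\infty$, $\e_k\to0$ and $c>0$ such that, with $q_k=q(t_k)$ and $t_k(s)=t_ke^{s/q_k}$,
\begin{enumerate}
\item[(a)] $q(t_k(s))\le q_ke^{\e_ks}$ for all $s\ge0$;
\item[(b)] $t\lambda(p,t)\ge cq_k$ for all $t\ge t_k(-1)$;
\item[(c)] $g(t_k)\le e^{-c\tau_k}g_0$ at $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q[\sigma]$ for the value of $q$ at the time when $\tau=\sigma$. Fix $K\ge5$ with $c_0(K-4)\ge3$. Since $\int^\infty d\sigma/q[\sigma]=\int^\infty dt/t=\infty$, there is a sequence $T=T_k\to\infty$ with
\begin{equation}\label{window}
q[KT]\le K^2q[T].
\end{equation}

Define $t^*$ by $\tau(t^*)=(K-4)T$, and let $\varrho^2=1/R(p,t^*)$. For large $T$ we have $\varrho^2=t^*/q(t^*)\le t^*/2$. By \eqref{window}, $\tau(t^*+\varrho^2)\le\tau(t^*)+K^2$. Lemma \ref{l-har}(a) therefore gives
\[
R\le2eK^2\varrho^{-2}\quad\text{on }\{d_{t^*}(p,\cdot)<\varrho\}\times[t^*-\varrho^2,t^*].
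\]
As the bisectional curvature is nonnegative, $R$ bounds the whole curvature tensor. By Theorem \ref{t-app}(d), Lemma \ref{l-rate} applies at time $t^*$ with $\Lambda$ independent of $T$. So for large $T$, every $g_0$-unit covector $\xi$ at $p$ has
\begin{equation}\label{2T}
\log|\xi|^2_{g(t^*)}\ge2T .
\end{equation}

At the time $t_-$ with $\tau(t_-)=T$ we have $\log|\xi|^2\le T$, and $\log(t^*/t_-)\le KT/q[T]$. By Lemma \ref{l-har}(b), the slope of $\log|\xi|^2$ with respect to $\log t$ is at least $q[T]/K$ at $t^*$. The least of these slopes is $t^*\lambda(p,t^*)$. Hence
\begin{equation}\label{pinch}
t\lambda(p,t)\ge q[T]/K\qquad(t\ge t^*).
\end{equation}

Now let $\tau_k$ maximize $\log q[\sigma]-3\sigma T^{-1}\log K$ over $[(K-3)T,KT]$, and let $t_k$ be the corresponding time. Comparison with the left endpoint and \eqref{window} give $\tau_k\le(K-2)T$. Also $\tau(t_k(-1))\ge\tau_k-1$, so $t_k(-1)\ge t^*$. Thus (b) and (c) follow from \eqref{window}, \eqref{2T} and \eqref{pinch}.

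It remains to prove (a). While $\tau(t_k(s))\le KT$ we have $\tau(t_k(s))-\tau_k\le K^2s$, so
\[
\log\frac{q(t_k(s))}{q_k}\le\frac{3K^2\log K}{T}\,s .
\]
For later times $s\ge2T/K^2$, and \eqref{Rp} gives $\log(q(t_k(s))/q_k)\le\log(Ct_k)+s/q_k$. Since $q\to\infty$, we have $\log t_k=o(T)$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sol}]
Take $t_k$ from Lemma \ref{l-times}. Part (iii) follows from (c) of that lemma and \eqref{Rp}. For $t=t_k(s)$ put
\[
g_k(s)=R_kg(t),\qquad f_k(s)=\psi_t-\tau_k,\qquad\rho_k(x,s)=tR(x,t)/q_k .
\]
Then $\p_sg_k=-e^{s/q_k}\Ric$ and $\p_sf_k=\rho_k$. The scalar curvature of $g_k(s)$ is $e^{-s/q_k}\rho_k$. Let $B_k(L)$ be the ball of radius $L$ about $p$ for $g_k(0)$.

\medskip
STEP 1: \emph{Curvature bounds.} The function $\rho_k$ is nondecreasing in $s$, and $\rho_k(p,0)=1$. By Lemmas \ref{l-har}(a) and \ref{l-times}(a),
\begin{equation}\label{rho}
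\rho_k(x,s)\le\exp\Big(\e_ks'+\frac{L^2}{s'-s}\Big)\qquad(x\in B_k(L),\ 0\le s<s').
\end{equation}
So the curvature is bounded on $B_k(L)$ for bounded $s$, and $\rho_k\le C_Le^{\e_ks}$ there for $s\ge0$. Taking $s'$ large, we also get $\rho_k\le1+o(1)$ as $k\to\infty$, uniformly on $B_k(L)$ for bounded $s$.

The metrics $g_k(s)$, $-1\le s\le0$, are uniformly equivalent on $B_k(L)$. Apply Lemma \ref{l-har}(a) to $\lambda$ along a minimizing $g_k(0)$-geodesic issuing from $p$, over this time interval. By Lemma \ref{l-times}(b), we find $t\lambda\ge c_Lq_k$ on $B_k(L)$ for $s\ge0$. Consequently
\begin{equation}\label{decay}
g_k(s')\le e^{-c_L(s'-s)}g_k(s)\quad\text{on }B_k(L),\qquad0\le s\le s'.
\end{equation}

\medskip
STEP 2: \emph{Gradient bound.} For $0\le s<s'$, Lemma \ref{l-har}(c) gives
\[
|\p f_k(s')-\p f_k(s)|^2_{g_k(s)}\le\rho_k(s')-\rho_k(s).
\]
Recall that $\p\psi_t\to0$ as $t\to\infty$. Divide $[s,\infty)$ into $[s,s_1]$ and the unit intervals that follow it. By \eqref{decay}, on $B_k(L)$,
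\[
|\p f_k(s)|_{g_k(s)}\le\sqrt{\rho_k(s_1)-\rho_k(s)}+\sum_{j\ge0}\sqrt{\rho_k(s_1+j+1)}\;e^{-c_L(s_1+j-s)/2}.
\]
Once $\e_k<c_L/2$, the sum is at most $C_Le^{c_Ls/2-c_Ls_1/4}$. Letting $k\to\infty$ and then $s_1\to\infty$, we obtain
\begin{equation}\label{grad}
\rho_k+|\p f_k|^2\le1+o(1)
\end{equation}
uniformly on $B_k(L)$ for bounded $s\ge0$.

\medskip
STEP 3: \emph{The limit.} Let $\Phi_k:\B\to M$ be the local biholomorphisms given by Theorem \ref{t-app}(d) for $g_k(0)$. By Shi's derivative estimates, \eqref{grad} and elliptic estimates, the pullbacks of $g_k(s)$ and $f_k(s)$ subconverge smoothly on $\B\times[0,\infty)$. The limit is a K\"ahler-Ricci flow together with a function $f$ satisfying $\p_sf=\Delta f$ and $f_{i\bar j}=R_{i\bar j}>0$. For $Q=R+|\p f|^2$ we have
\[
(\p_s-\Delta)Q=|R_{i\bar j}|^2-|f_{i\bar j}|^2-|\nabla_i\nabla_jf|^2=-|\nabla_i\nabla_jf|^2 .
\]
Moreover $Q\le1$ by \eqref{grad}, while $R(0,s)=1$. The strong maximum principle gives $Q\equiv1$, $\nabla_i\nabla_jf=0$ and $df=0$ at the origin.

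In particular $f$ is strictly convex. Hence for some $\delta>0$ and all large $k$, the function $f_k$ is strictly convex on $B_k(\delta)\subset M$ and has a critical point whose distance from $p$ tends to $0$. There is no geodesic loop in $B_k(\delta)$ based at this point, because $f_k$ would increase strictly along it. Since the curvature is bounded, the injectivity radius at this point, and so at $p$, is bounded below.

Hamilton's compactness theorem \cite{Ha} now gives a complete pointed limit of a subsequence. The argument with $Q$ applies on all of this limit and proves (i). After restricting to a smaller ball and rescaling it, the $\Phi_k$ are embeddings with the stated bounds. Finally, $g_k\le Cg(t_k)\to0$ on compact sets, and $\Phi_k(\frac12\B)$ contains $B_k(c)$. This proves (ii).
\end{proof}

By (ii), $M$ is an increasing union of domains biholomorphic to a ball, and so is simply connected. Hence there is a nowhere vanishing holomorphic $n$-form $\Omega$ with $|\Omega|^2_{g(t)}=e^{\psi_t}$. By (ii) and \eqref{Rp},
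\begin{equation}\label{chart}
\psi_t\circ\Phi_k\le\tau_k+C\quad(t\le t_k),\qquad\Phi_k^*d\mu\ge c\,dV_e .
\end{equation}

\section{Polynomial coordinates}

We keep the sequence $t_k$ and the charts $\Phi_k$ of Theorem \ref{t-sol}. This section is devoted to the following result.

\begin{thm}\label{t-coord}
Suppose $q(t)\to\infty$. There is a biholomorphism $z:M\to\C^n$ which satisfies \eqref{tame} and for which $d\mu$ is a constant multiple of $dV_e$.
\end{thm}

We measure growth in the charts. For $u:M\to[-\infty,\infty)$ let
\[
\nu(u)=\inf_{0<\delta<1}\ \limsup_{k\to\infty}\ \frac1{\tau_k}\sup_{\delta\B}u\circ\Phi_k .
\]
For a holomorphic function $h$ put $\deg h=\nu(\log|h|^2)$. For a holomorphic vector field $V$, define $\deg V$ in the same way, using $\log|\Phi_k^*V|^2_{g_e}$ in the $k$-th chart. The degree of a sum is at most the maximum of the degrees. Also
\begin{equation}\label{deg}
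\deg(hh')\le\deg h+\deg h',\qquad\deg(Vh)\le\deg V+\deg h,
\end{equation}
the second inequality by the Cauchy estimates. Let $\cA_d$ be the space of holomorphic functions of degree at most $d$, and let $\cA=\bigcup_d\cA_d$. This is a ring.

\begin{lem}\label{l-deg}
\begin{enumerate}
\item[(a)] Each $\cA_d$ is finite dimensional.
\item[(b)] If $\nu(u)<\infty$ and $h$ is holomorphic with $\int|h|^2e^{-u}d\mu<\infty$, then $h\in\cA$.
\item[(c)] $\cA$ separates points and contains local coordinates at each point.
\item[(d)] There is $\e>0$ such that $\deg V\le\e$ implies $\deg V\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $h$ vanish to order exactly $m$ at $p$. By Theorem \ref{t-sol}(iii), $(d\Phi_k)_0(\B)$ contains the $g_0$-ball of radius $ce^{c\tau_k/2}$ in $T_pM$. The Cauchy estimate for the leading Taylor term of $h\circ\Phi_k$ gives $\deg h\ge cm$, with $c$ independent of $h$. So $\cA_d$ injects into a space of jets at $p$.

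(b) This follows from \eqref{chart} and the mean value inequality in $\B$.

(c) A square integrable section of $K_M^{-m}$ is of the form $h\Omega^{-m}$ with $\int|h|^2e^{-(m+1)\psi_0}d\mu<\infty$. Since $\nu(\psi_0)\le1$, we have $h\in\cA$. Now apply Theorem \ref{t-app}(b).

(d) Let $h_1,\dots,h_n\in\cA_d$ be local coordinates at $p$. The map $V\mapsto(Vh_1,\dots,Vh_n)$ injects $\{\deg V\le1\}$ into $(\cA_{d+1})^n$. So the finite dimensional spaces $\{\deg V\le\e\}$ stabilize as $\e\downarrow0$.
\end{proof}

Let $X=\nabla^{1,0}f$ be the soliton field on $S$. It is holomorphic, $|X|\le1$, and it vanishes at $o$. The eigenvalues $a_1,\dots,a_n$ of its linear part at $o$ are those of $\Ric$, so they are positive. The next proposition is the main step of the proof.

\begin{prop}\label{p-euler}
For large $k$ there are holomorphic vector fields $V_k$ on $M$ with $\deg V_k\le0$ which converge to $X$ under the convergence of Theorem \ref{t-sol}.
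\end{prop}

\begin{proof}
Take $\e$ from Lemma \ref{l-deg}(d), and let $L\ge1$. The function $f$ is strictly convex with minimum $0$ at $o$, so it grows at least linearly. Hence $\{f\le L+2\}$ is compact, with volume at most $CL^{2n}$. For large $k$, the component $U_k$ of $\{f_k<L+1\}$ containing $p$ lies in the part of $M$ corresponding to this set.

Let $\eta$ be a cutoff function with $\eta=1$ on $(-\infty,L]$, $\eta=0$ on $[L+\frac12,\infty)$ and $|\eta'|\le4$. Let $W_k=\nabla^{1,0}f_k$ with respect to $g_k$. Define $Y_k=\eta(f_k)W_k$ on $U_k$ and $Y_k=0$ elsewhere. Then $Y_k$ is smooth and compactly supported, and on $U_k$
\begin{equation}\label{dbarY}
\dbar Y_k=\eta'(f_k)\,\dbar f_k\otimes W_k+\eta(f_k)\,\dbar W_k .
\end{equation}

On all of $M$ we use the weight
\[
\varphi_k=\chi(f_k),\qquad\chi(x)=\frac\e2\big(x+\log(1+e^{x-L})\big).
\]
We have $\e x/2\le\chi(x)\le\e x^++\e$, $\chi'\ge\e/2$ and $\chi''>0$, and $\chi''\ge c\e$ on $[L,L+1]$. Thus
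\[
\theta_k:=\ddb\varphi_k\ge\frac\e2\Ric(g_k)+\chi''(f_k)\sqrt{-1}\,\p f_k\wedge\dbar f_k>0 .
\]

Measure the form part of \eqref{dbarY} by $\theta_k$ and the vector part by $g_k$. The first term then has squared norm at most $C/\e$, and it is supported where $\varphi_k\ge\e L/2$. The second term tends to zero uniformly as $k\to\infty$ with $L$ fixed, because $X$ is holomorphic and $\Ric(g_S)>0$. By Theorem \ref{t-app}(a) there are vector fields $Z_k$ with $\dbar Z_k=\dbar Y_k$ and
\[
\limsup_{k\to\infty}\int_M|Z_k|^2_{g_k}e^{-\varphi_k}dV_{g_k}\le C\e^{-1}L^{2n}e^{-\e L/2}.
\]
Let $L=L_k$ tend to infinity so slowly that these integrals tend to zero. Then $V_k=Y_k-Z_k$ is holomorphic. It converges to $X$ in $L^2_{\rm loc}$, and hence smoothly.

Now fix $k$. Since $\varphi_k\le\e\psi_{t_k}^++\e$,
\[
\int_M|V_k|^2_{g(t_k)}\,e^{-\e\psi^+_{t_k}}\,dV_{t_k}<\infty .
\]
For $j\ge k$ we have $g_j\le Cg(t_k)$ on $M$, and $\psi_{t_k}\le\tau_j+C$ on $\Phi_j(\B)$. Therefore
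\[
\int_\B|\Phi_j^*V_k|^2\,dV_e\le C_k\,e^{\e\tau_j}.
\]
The mean value inequality gives $\deg V_k\le\e$. By the choice of $\e$, $\deg V_k\le0$.
\end{proof}

For large $k$, the field $V_k$ has a zero $x_k$ converging to $o$, and the eigenvalues of its linear part there converge to the $a_i$. So the following lemma applies to it.

\begin{lem}\label{l-alg}
Let $V$ be a holomorphic vector field with $\deg V\le0$. Suppose $V(x)=0$, and that the eigenvalues $\alpha_1,\dots,\alpha_n$ of its linear part at $x$ have positive real parts. Then $\cA=\C[z_1,\dots,z_n]$, where the $z_i$ are coordinates centered at $x$ and $z_i$ is a generalized eigenfunction of $V$ with eigenvalue $\alpha_i$.
\end{lem}

\begin{proof}
By \eqref{deg}, $V$ preserves each of the finite dimensional spaces $\cA_d$. So $\cA$ is the direct sum of the generalized eigenspaces $\cA^\alpha$ of $V$, and $\cA^\alpha\cA^\beta\subset\cA^{\alpha+\beta}$.

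Let $\mathfrak m$ be the ideal of germs vanishing at $x$. Each $\cA\cap\mathfrak m^l$ is $V$-invariant. The map $\cA\cap\mathfrak m\to\mathfrak m/\mathfrak m^2$ commutes with $V$, and is onto by Lemma \ref{l-deg}(c). We can therefore choose $z_i\in\cA^{\alpha_i}\cap\mathfrak m$ which are coordinates at $x$.

Let $h\in\cA^\alpha$, and choose $l$ with $l\min_i\operatorname{Re}\alpha_i>\operatorname{Re}\alpha$. Then $\alpha$ is not an eigenvalue of $V$ on $\mathfrak m^j/\mathfrak m^{j+1}$ for any $j\ge l$. Hence $\cA^\alpha\cap\mathfrak m^l=0$. Let $P(z)$ be the Taylor polynomial of $h$ of degree $l-1$. Then $h-P(z)\in\cA\cap\mathfrak m^l$, so its component in $\cA^\alpha$ vanishes. Each monomial in $z$ is a generalized eigenfunction, so this says that $h$ is a sum of some of the terms of $P(z)$.
\end{proof}

The last ingredient turns information about holomorphic functions into pointwise estimates. It is a global form of the argument in Demailly's approximation theorem \cite{De}.

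\begin{lem}\label{l-transfer}
Let $D\subset\C^n$ be a pseudoconvex domain and $u$ a continuous plurisubharmonic function on $D$. Suppose that every holomorphic $h$ on $D$ with
\[
\|h\|^2:=\int_D|h|^2e^{-u}(1+|z|^2)^{-n-1}dV_e<\infty
\]
is a polynomial. Then $u\le C\log(2+|z|)$.
\end{lem}

\begin{proof}
These functions form a Hilbert space, which is finite dimensional by Baire's theorem. Let $P_1,\dots,P_l$ be an orthonormal basis. For $x\in D$, Theorem \ref{t-app}(c) gives $h$ with $h(x)=1$ and $\|h\|^2\le C(1+|x|^2)^{n+1}e^{-u(x)}$. Since $1\le\|h\|^2\sum_a|P_a(x)|^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-coord}]
Apply Lemma \ref{l-alg} to one of the fields $V_k$, so that $\cA=\C[z]$. By Lemma \ref{l-deg}(c), $z$ is an injective immersion. It therefore identifies $M$ with a domain $D\subset\C^n$. This domain is pseudoconvex, being an increasing union of pseudoconvex domains.

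Write $dz_1\wedge\dots\wedge dz_n=J\Omega$. The Cauchy estimates and \eqref{chart} show that $J\in\cA$. Since $J$ has no zeros, $C\tau_k-\log|J\circ\Phi_k|$ is a positive harmonic function on a fixed ball $\delta\B$ for large $k$. Its value at $0$ is $O(\tau_k)$, so Harnack's inequality gives $1/J\in\cA$. The units of $\C[z]$ are constants. Hence $J$ is constant, and $d\mu$ is a constant multiple of $dV_e$.

As $\nu(\log(1+|z|^2))<\infty$, Lemmas \ref{l-deg}(b) and \ref{l-transfer} now show that, for continuous plurisubharmonic $u$,
\begin{equation}\label{principle}
\nu(u)<\infty\quad\Longrightarrow\quad u\le C\log(2+|z|).
\end{equation}

Suppose $D\ne\C^n$, and let $u=-\log\operatorname{dist}(z,\p D)$. This function is plurisubharmonic. On a fixed ball $\delta\B$, the map $G_k=z\circ\Phi_k$ and its first two derivatives are bounded by $e^{C\tau_k}$. Also $|\det dG_k|\ge c$ by \eqref{chart}. By the quantitative inverse function theorem, $D$ contains the ball of radius $e^{-C'\tau_k}$ about each point of $G_k(\frac\delta2\B)$. So $\nu(u)<\infty$. Then \eqref{principle} says that $u$ is bounded above on bounded subsets of $D$, which is false. Hence $D=\C^n$.

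Finally let $u=\log\sum_i|dz_i|^2_{g_0}$. It is plurisubharmonic because the bisectional curvature is nonnegative. Since $g_k\le Cg_0$, we have $|dz_i|_{g_0}\le C|dz_i|_{g_k}$, and the Cauchy estimates give $\nu(u)<\infty$. Now \eqref{principle} gives \eqref{tame}.
\end{proof}

\section{Uniqueness and growth}

We first treat the case left out of \S3 and \S4. Write $dz=dz_1\wedge\dots\wedge dz_n$.

\begin{prop}\label{p-max}
\begin{enumerate}
\item[(a)] Suppose $g_0$ has maximal volume growth. Then the coordinates $z$ of Theorem \ref{t-app}(f) satisfy \eqref{tame}, and $\C[z]$ is the ring of holomorphic functions of polynomial growth.
\item[(b)] Suppose $q(t)$ is bounded. Then $g_0$ has maximal volume growth, and in these coordinates $d\mu$ is a constant multiple of $dV_e$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the dimension estimate in Theorem \ref{t-app}(f), a holomorphic function of polynomial growth is algebraic over $\C[z]$. Being entire, it is a polynomial.

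By the gradient estimate, $u=\log\sum_i|dz_i|^2_{g_0}$ and $\log|dz|^2_{g_0}$ are at most $C\log(2+r)$. Let $h$ have finite norm in the sense of Lemma \ref{l-transfer}. Then the integral of the subharmonic function $|h\,dz|^2_{g_0}$ over $B(r)$ grows polynomially. By the mean value inequality, $|h\,dz|_{g_0}$ has polynomial growth. Lemma \ref{l-div}, applied to $\log|h\,dz|^2$ and $\log|dz|^2$, shows that $h$ has polynomial growth. So $h$ is a polynomial, and Lemma \ref{l-transfer} gives \eqref{tame}.

(b) Let $t\ge2$. By Lemma \ref{l-har}(a), $t'R(\cdot,t')\le C$ on $B(\sqrt t)$ for all $t'\ge t$. Summing Lemma \ref{l-har}(c) over the intervals $[2^jt,2^{j+1}t]$ gives $|\p\psi_t|_{g(t)}\le C/\sqrt t$ there. Hence on $B(\sqrt t)$
\[
\psi_0\le\psi_t\le\tau(t)+C\le C\log t .
\]
So $\psi_0\le C\log(2+r)$. Theorem \ref{t-app}(b), with the weight $m\psi_0$, and the mean value inequality give a nonconstant holomorphic function of polynomial growth. By Theorem \ref{t-app}(f), the volume growth is maximal.

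The function $\log|dz|^2_{g_0}-\psi_0$ is pluriharmonic. It is at most $C\log(2+r)$ by Lemma \ref{l-div}, so it is constant by the gradient estimate.
\end{proof}

Next we show that \eqref{tame} determines the algebraic structure.

\begin{prop}\label{p-field}
If a biholomorphism $z:M\to\C^n$ satisfies \eqref{tame}, then $\cK(M)=\C(z)$ and $\cP(M)=\C[z]$.
\end{prop}

\begin{proof}
A section $h\,(dz)^{-m}$ is square integrable exactly when $\int|h|^2|dz|_{g_0}^{-2m-2}dV_e<\infty$. By \eqref{tame}, $h$ is then a polynomial of degree at most $C(m+1)$. Thus $\cK(M)\subset\C(z)$, and each space of square integrable sections has a finite basis.

By Theorem \ref{t-app}(b), $\cK(M)$ has transcendence degree $n$. So it is the function field of a variety $Y$, and the inclusion corresponds to a generically finite rational map $\pi:\C^n\dashrightarrow Y$. There are only countably many basis sections. Hence over a very general point of $Y$, the fiber has $\deg\pi$ points, no basis section vanishes at any of them, and each quotient of basis sections of the same weight is constant on the fiber. By Theorem \ref{t-app}(b), however, for any two distinct points some square integrable section vanishes at one and not at the other. Therefore $\deg\pi=1$ and $\cK(M)=\C(z)$. An entire rational function is a polynomial, which gives the last assertion.
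\end{proof}

\begin{prop}\label{p-growth}
Let $u$ be a smooth plurisubharmonic function on $M$ which is strictly plurisubharmonic near some point, and let $U(r)=1+\sup_{B(r)}u^+$. Then each $h\in\cP(M)$ satisfies $\log\|h\|_r\le C\,U(Cr)$ for $r\ge1$.
\end{prop}

\begin{proof}
The holomorphic functions satisfying such an estimate form a ring $\mathcal E$. By Theorem \ref{t-app}(b), there is a nonzero holomorphic $n$-form $\sigma$ with $\int|\sigma|^2e^{-lu}dV_0<\infty$ for some $l$. Since $|\sigma|^2$ is subharmonic, $\log|\sigma|^2\le CU(2r)$ on $B(r)$.

If $s$ is a square integrable holomorphic section of $K_M^{-m}$, then $s\sigma^m$ is a holomorphic function. It lies in $\mathcal E$ by the mean value inequality. So every element of $\cK(M)$ is a quotient $h_1/h_2$ of elements of $\mathcal E$. If the quotient is holomorphic, it lies in $\mathcal E$ by Lemma \ref{l-div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
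The function $q$ is nondecreasing, so Theorem \ref{t-coord} or Proposition \ref{p-max} gives a biholomorphism satisfying \eqref{tame}. By Proposition \ref{p-field}, the components of any such biholomorphism generate $\cP(M)$. This proves (i) and (ii).

For (iii), let $h'$ be a nonconstant holomorphic function and put $u=\log(1+|dh'|_{g_0}^2)$; a weight of this kind is used in \cite{Liu1}. Since the bisectional curvature is positive, $u$ is plurisubharmonic, and strictly so where $dh'\ne0$. The gradient estimate gives $U(r)\le C\log\|h'\|_{2r}$ for large $r$. So the $z_i$ have minimal growth by Proposition \ref{p-growth}. To see that they are of exponential type, take instead a smooth strictly plurisubharmonic $u\le C(1+r)$. Such a function is obtained by smoothing a Busemann function \cite{Wu,CZ05}.
\end{proof}

\begin{rem}
Holomorphic isometries of $g_0$ preserve $\cP(M)$, so they are polynomial maps in the coordinates $z$. Also, $\Ric(g_0)$ has the potential $\log|dz|^2_{g_0}\le C\log(2+|z|)$. It therefore extends to a closed positive current on $\C\mathbb P^n$, and $\int_M\Ric(g_0)^n<\infty$. This finiteness was first proved in \cite{DPS2}.
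\end{rem}

\section{Convergence}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from Proposition \ref{p-pot}, since $d\mu$ is a constant multiple of $dV_e$ by Theorem \ref{t-coord} and Proposition \ref{p-max}(b).

In (ii), Proposition \ref{p-max}(b) shows that $q\to\infty$, so \S3 and \S4 apply. By Theorem \ref{t-app}(g), there is a biholomorphism $w:S\to\C^n$ with $X=\sum a_iw_i\,\p/\p w_i$. It suffices to find a number $d$ and generators $y^k=(y_1^k,\dots,y^k_n)$ of $\cA$ which lie in $\cA_d$ and converge to $w$. Indeed, $\cA_d$ is finite dimensional, so the maps $A_k=y^k\circ z^{-1}$ are then polynomial automorphisms of bounded degree, and $(y^k)_*g_k\to w_*g_S$.

Fix an integer $m>\max a_i/\min a_i$. Choose $d$ so that $\cA_d$ contains all polynomials in $z$ of degree at most $m$. Then $\cA_d$ maps onto the space of $m$-jets at the zero $x_k$ of $V_k$, and this map commutes with $V_k$. In the charts $\Phi_k$, the action of $V_k$ on these jets converges to the action of $X$ on $m$-jets at $o$.

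Choose a small disc about $a_i$ whose closure contains no other number of the form $I\cdot a$, where $I$ is a multi-index. Spectral projections depend continuously on the operator. So there is $y_i^k\in\cA_d$, lying in the sum of the generalized eigenspaces of $V_k$ with eigenvalues in this disc, whose $m$-jet at $x_k$ converges to that of $w_i$.

\medskip
{\it Claim 1}: For large $k$, the $y_i^k$ generate $\cA$.

\medskip
Apply Lemma \ref{l-alg} to $V_k$. We get generators $z^k_j$ with eigenvalues $\alpha_j^k\to a_j$. For large $k$, the number $I\cdot\alpha^k$ lies in the disc about $a_i$ exactly when $I\cdot a=a_i$. So if $z_j^k$ is given weight $a_j$, then $y_i^k$ is a weighted homogeneous polynomial of weight $a_i$. The linear part of $y^k$ is invertible. We can therefore solve for the $z_j^k$ as polynomials in $y^k$, in order of increasing weight.

\medskip
{\it Claim 2}: $y_i^k\to w_i$ smoothly on compact subsets of $S$.

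\medskip
Let $\ell=\dim\cA_d$. We have $Q_k(V_k)y_i^k=0$ for monic polynomials $Q_k(x)$ of degree $\ell$ which converge to $(x-a_i)^\ell$. This is an ordinary differential equation along the flow lines of $V_k$. Fix a small ball $U$ about $o$. The flow of $-X$ carries any compact set $E$ into a smaller concentric ball in bounded time, and so does the flow of $-V_k$ for large $k$. With the Cauchy estimates on $U$, this gives
\[
\sup_E|y_i^k|\le C_E\sup_U|y_i^k| .
\]

Hence every subsequence of $y_i^k/\max(1,\sup_U|y_i^k|)$ has a further subsequence converging smoothly on compact sets. The limit $y$ is holomorphic and $(X-a_i)^\ell y=0$. So $y$ is a polynomial in $w$ of weight $a_i$, and is determined by its $m$-jet. If $\sup_U|y_i^k|$ were unbounded, we would get a nonzero limit with zero $m$-jet, which is impossible. Thus the $y_i^k$ are bounded on $U$, and every limit of them equals $w_i$. This proves the claim and the theorem.
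\end{proof}

\appendix
\section{}

We state here the known results used above. Below, $\operatorname{Av}_B$ denotes the average over a ball $B$.

\begin{thm}\label{t-app}
Let $(M^n,g)$ be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature.
\begin{enumerate}
\item[(a)] {\rm(H\"ormander, Demailly, Demailly-Skoda; see \cite{De,DS}.)} Let $E$ be $T^{1,0}M$ or $K_M^{-m}$ with $m\ge-1$. Then $E\otimes K_M^{-1}$ is Nakano semipositive. Consequently, let $\varphi$ be smooth with $\theta=\ddb\varphi>0$, and let $\beta$ be a smooth compactly supported $\dbar$-closed $(0,1)$-form with values in $E$. Then $\beta=\dbar Z$ for a smooth $Z$ with
\[
\int|Z|^2e^{-\varphi}dV\le\int|\beta|^2_\theta\,e^{-\varphi}dV .
\]
Here $|\beta|_\theta$ uses $\theta$ on the form part and $g$ on $E$.

\item[(b)] {\rm(The same estimate with logarithmic poles \cite{De}.)} Let $u$ be smooth and plurisubharmonic, and strictly so near finitely many given points. For large $m$, the holomorphic functions in $L^2(e^{-mu}dV)$ take arbitrary $1$-jets at these points, and so do the holomorphic $n$-forms. If $\Ric>0$, the same holds for the square integrable holomorphic sections of $K_M^{-m}$.

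\item[(c)] {\rm(Ohsawa-Takegoshi \cite{OT}, in the form of \cite[Chapter 13]{De}.)} Let $u$ be continuous and plurisubharmonic on a pseudoconvex domain $D\subset\C^n$, and let $x\in D$. There is a holomorphic $h$ on $D$ with $h(x)=1$ and
\[
\int_D|h|^2e^{-u}(1+|z-x|^2)^{-n-1}dV_e\le C(n)e^{-u(x)} .
\]

\item[(d)] {\rm(Shi \cite{Shi}, Tian-Yau \cite{TY}; see also \cite{CT06}. Both arguments are local.)} Let $g(s)$, $-1\le s\le0$, be a complete K\"ahler-Ricci flow whose curvature is bounded by $\Lambda$ on $B_{g(0)}(p,1)\times[-1,0]$. There is a local biholomorphism $\Phi:\B\to B_{g(0)}(p,1)$ with $\Phi(0)=p$ and $C^{-1}g_e\le\Phi^*g(0)\le Cg_e$. The constant $C$, and bounds for the derivatives of $\Phi^*g(0)$ of each order, depend only on $n$ and $\Lambda$.

\item[(e)] {\rm(\cite{LS,SC,CY}.)} If $w\ge0$ is subharmonic and $a>0$, then $\sup_{B(r)}w^a\le C\operatorname{Av}_{B(2r)}w^a$. There is $a=a(n)>0$ such that $\operatorname{Av}_{B(2r)}w^a\le C\inf_{B(r)}w^a$ for every superharmonic $w\ge0$ on $B(8r)$. If $w$ is harmonic, then $\sup_{B(r)}|\nabla w|\le Cr^{-1}\sup_{B(2r)}(w-w(p))$.

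\item[(f)] {\rm(\cite{Ni,CFYZ}, Liu \cite{Liu1,Liu3}.)} The holomorphic functions of polynomial growth of order at most $d$ form a space of dimension at most $C(1+d)^n$. If one of them is nonconstant and the universal cover does not split, then $g$ has maximal volume growth. If $g$ has maximal volume growth, there is a biholomorphism $z:M\to\C^n$ whose components have polynomial growth.

\item[(g)] {\rm(Bryant \cite{Br}; see also \cite{CT05}.)} Suppose $f_{i\bar j}=R_{i\bar j}>0$, $\nabla_i\nabla_jf=0$, and $f$ has a critical point. Then there is a biholomorphism onto $\C^n$ under which $\nabla^{1,0}f$ is a diagonal linear vector field.
\end{enumerate}
\end{thm}

The following standard consequence of (e) is used to divide holomorphic objects; compare \cite{Mok}.

\begin{lem}\label{l-div}
Let $U\ge1$ be nondecreasing. Let $w_1$ and $w_2\not\equiv-\infty$ be subharmonic, with $w_1,w_2\le U(r)$ on $B(r)$ for all $r\geq1$. If $w_1-w_2$ agrees almost everywhere with a subharmonic function $w$, then $w\le CU(8r)$ on $B(r)$ for all $r\ge1$.
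\end{lem}

\begin{proof}
The function $U(8r)-w_2$ is nonnegative and superharmonic on $B(8r)$, and it dominates $w^+$. Its infimum over $B(r)$ is at most $CU(8r)$. Apply the second and then the first inequality in (e).
\end{proof}

\end{document}
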